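\documentclass[12pt]{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amssymb}
\title{A Reconstruction Theorem for Deligne-Mumford Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{algorithm}[equation]{Algorithm}

\newcommand{\eK}{\mathscr{K}}
\newcommand{\Mbar}{\overline{\mathscr{M}}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
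\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rk}{\mathrm{rk}}

\begin{document}

\begin{abstract}
We show that the Gromov-Witten theory of any smooth Deligne-Mumford stack with projective coarse moduli space can be reconstructed, in every genus, from that of finitely many smooth projective varieties. Such a stack is a quotient $[W^{ss}/GL_N]$ with $W$ smooth and projective, and the varieties are the components of the fixed locus of a maximal torus in $W$. The recursion covers twisted sectors, descendants, and classes on the moduli space of curves. It extends the first reconstruction theorem to stacks and gives new cases of the Levine-Pandharipande conjecture.
\end{abstract}

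\maketitle

\section{Introduction}

This paper gives a recursion which expresses the Gromov-Witten invariants of a Deligne-Mumford stack in terms of those of ordinary varieties. The model for such results is the first reconstruction theorem of Kontsevich and Manin \cite{KM}, which recovers the genus $0$ theory of a variety from its $2$-point invariants when divisors generate the cohomology. In \cite{Ca2}, Cadman computed the genus $0$ invariants of the square root stack $\bP^2_{D,2}$ from a few initial values, and asked whether stacks admit a reconstruction theorem of any kind. The difficulty lies in the twisted sectors. Their classes are not generated by divisors and satisfy no divisor equation, so even a single degree can carry infinitely many essentially different invariants.

Our answer places no condition on the cohomology, the stabilizer groups, or the genus. Let $\fX$ be a smooth proper Deligne-Mumford stack with projective coarse moduli space. It can be written as a geometric invariant theory quotient $[W^{ss}/G]$, where $W$ is a smooth projective variety and $G=GL_N$. Let $T\subseteq G$ be a maximal torus. Theorems \ref{thm:git} and \ref{thm:main} say that \emph{every genus $g$ descendant invariant of $\fX$ is a polynomial in the invariants of genus at most $g$ of the components of $W^T$.} The polynomial is produced by a terminating recursion, whose coefficients come from ordinary intersection theory and from tautological integrals on $\Mbar_{g,n}$. The same holds for Gromov-Witten classes in the homology of $\Mbar_{g,n}$.

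As an illustration, take the $r$th root stack $X_{D,r}$ of a variety along a smooth connected divisor \cite{Ca1}. Blow up $X\times\bP^1$ along $D\times\{0\}$, and then $r-1$ more times along fixed copies of $D$, so that a component of multiplicity $r$ appears over $D$. This gives a variety $W$ with a $\bC^*$-action, one of whose quotients is $X_{D,r}$. Its fixed components are copies of $X$ and $D$. So the invariants of $\bP^2_{D,r}$ in all genera come from those of the plane and the curve.

There are two general consequences. If the cohomology of each component of $W^T$ is generated by divisors, then the $2$-point invariants of these components determine all genus $0$ invariants of $\fX$. Secondly, Levine and Pandharipande \cite{LP} conjectured that the Gromov-Witten classes of varieties are tautological (see \cite[\S 5.2]{Ra} for recent progress). We show that their conjecture implies its analogue for all stacks. We prove it outright, with an algorithm for the classes, for orbifold quotients of products of Grassmannians by general or special linear groups and for fine moduli spaces of representations of acyclic quivers.

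Several special cases were known. Rose \cite{Ro} extended the theorem of Kontsevich and Manin to stacks in genus $0$, under a generation hypothesis on the orbifold cohomology. In all genera, there are results for toric stacks \cite{Li}, banded gerbes \cite{TT}, root stacks \cite{TY,CDW}, and weighted blowups \cite{CDW}, the last two in the spirit of \cite{MP}. For quotients, the quantum Kirwan map \cite{Wo} and the wall-crossing theorem of \cite{GYY} concern genus $0$. One might try to treat a general stack by blowups and root constructions, but the centers that arise carry gerbes with ramified Brauer classes, which need not descend to varieties. We avoid them by passing to a flag bundle, after which only gerbes of roots of line bundles occur.

The proof uses one recursion in three ways. We place a stack as an extremal fixed component of a $\bC^*$-action, with a very positive normal bundle. An invariant of the component then appears in the localization formula multiplied by a negative power of the equivariant parameter, so the other terms must cancel it. This use of positivity is due to Fan and Lee \cite{FL}, who applied it to hypersurfaces. The ambient stacks are projective bundles, root stacks, and the master spaces of Thaddeus \cite{Th}. In each case the normal bundle can be made as positive as we like, while the other fixed components change at most by root gerbes. Descending to $W^T$ through successive walls follows Guillemin and Kalkman \cite{GK}, and using a flag variety to simplify the walls goes back to \cite{DH,Th}.

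We do not obtain a closed formula, and we do not distinguish curve classes which differ by torsion. The varieties depend on the presentation of $\fX$ and may have larger dimension than $\fX$.

Section \ref{sec:classes} says precisely what is meant by reconstruction and treats degree $0$. Section \ref{sec:recursion} proves the recursion and applies it to projective bundles and root gerbes. Section \ref{sec:git} applies it to variation of quotients. Section \ref{sec:reconstruction} contains the main theorems, the algorithm, and the applications.
\smallskip

\noindent{\bf Notation and conventions}

We work over $\bC$, and homology and cohomology have rational coefficients. A \emph{projective stack} is a smooth, connected, proper Deligne-Mumford stack with projective coarse moduli space. Its generic stabilizer may be nontrivial. Ample classes and curve classes $\beta\in H_2(\fX,\bQ)$ are taken on the coarse space. As in \cite{Ca2}, $\widehat{\fX}$ denotes the coarse moduli space of the inertia stack. Stable points of a group action are required to have finite stabilizers. We write $\Eu$ for the (equivariant) Euler class.

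\section{Gromov-Witten classes}
\label{sec:classes}

\subsection{Preliminaries}

Let $\fX$ be a projective stack and let $\eK=\eK_{g,n}(\fX,\beta)$ be the stack of twisted stable maps, with virtual class $[\eK]^v$ \cite{AGV}. We write $\pi$ for the projection from the universal curve, $f$ for the universal map, $e_i:\eK\to\widehat{\fX}$ for the evaluation maps, and $\psi_i$ for the cotangent classes of the coarse curve. Let $\rho:\eK\to\Mbar_{g,n}$ be the forgetful map, where $\Mbar_{g,n}$ is a point if $2g-2+n\le0$. The \emph{Gromov-Witten classes} of $\fX$ are
$$\Omega^{\fX}_{g,\beta}(\gamma_1\psi^{k_1},\ldots,\gamma_n\psi^{k_n})=\rho_*\Big(\prod_{i=1}^n\psi_i^{k_i}e_i^*\gamma_i\cap[\eK]^v\Big)\in H_*(\Mbar_{g,n}),$$
where $\gamma_i\in H^*(\widehat{\fX})$. Their degrees are the descendant invariants.

We call a computation \emph{classical} if it takes place in the ordinary or equivariant cohomology of explicitly given projective stacks, of their inertia stacks, or of the stacks $\fX^H$ of section \ref{subsec:zero}. It may use Chern classes, pullback and pushforward, the K\"unneth decomposition of the diagonal, and the cycles traced out by the ends of orbits of a given $\bC^*$-action. It may also use the finite list of effective classes of bounded degree, or any finite list containing it. No virtual class is involved.

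\begin{definition}
Let $\sS$ be a collection of projective stacks. We say that $\fX$ \emph{reduces to} $\sS$ if there is a terminating procedure which writes each genus $g$ Gromov-Witten class of $\fX$ as a finite linear combination of classes
\begin{equation}
\label{eq:compound}
\xi_*(\theta_1\times\cdots\times\theta_m),
\end{equation}
with coefficients and insertions found by classical computations. Here $\xi$ is a composition of gluing and forgetful maps, and each $\theta_j$ is either an explicit tautological class or a Gromov-Witten class of genus at most $g$ of a member of $\sS$. Factors whose moduli space is a point act as scalars.
\end{definition}

This relation is transitive. Taking degrees in (\ref{eq:compound}) expresses the invariants of $\fX$ as polynomials in those of the members of $\sS$.

\subsection{Twisted classes}

A \emph{twisted class} is defined like a Gromov-Witten class, with an additional factor which is a polynomial in classes $\ch_l(R\pi_*f^*E)$ for vector bundles $E$ on $\fX$. Tseng \cite[\S 7]{Ts}, extending \cite{FP}, computed $\ch_l(R\pi_*f^*E)\cap[\eK]^v$ from the Riemann-Roch theorem of To\"en \cite{To}. It is the sum of a pushforward from the universal curve, terms at the markings, and a pushforward from the nodal locus. Each term is a universal polynomial in cotangent classes and Chern characters of the eigenbundles of $E$ on the inertia stack. Applying this repeatedly, together with the splitting axiom, gives the following.

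\begin{prop}[Tseng]
\label{prop:twisted}
A twisted class of $\fX$ of genus $g$ and curve class $\beta$ is a classically computable linear combination of classes (\ref{eq:compound}), in which the $\theta_j$ are Gromov-Witten classes of $\fX$ of genus at most $g$ whose curve classes add up to $\beta$.
\end{prop}

\subsection{Degree 0}
\label{subsec:zero}

Unlike a variety, a stack has nontrivial invariants in degree $0$ with any number of markings. These are governed by the stabilizer groups.

For a finite group $H$, let $\fX^H$ be the stack of pairs consisting of a point $x$ of $\fX$ and an injective homomorphism $H\to\Aut(x)$. It is smooth and proper, and it is empty for all but finitely many $H$. Each $h\in H$ gives a map $\varepsilon_h:\fX^H\to\widehat{\fX}$. The pullback of $T\fX$ under $\fX^H\times BH\to\fX$ splits as $\bigoplus_\sigma T_\sigma\boxtimes\sigma$, where $\sigma$ runs over the irreducible representations of $H$. Let $\eK^\circ_{g,n}(BH)\subseteq\eK_{g,n}(BH)$ be the open and closed substack on which the $H$-cover is connected.

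\begin{prop}
\label{prop:zero}
Every Gromov-Witten class of $\fX$ with $\beta=0$ is a classically computable linear combination of explicit tautological classes.
\end{prop}

\begin{proof}
\'Etale locally on its coarse space, $\fX$ is $[U/\Gamma]$ with $U$ smooth and affine and $\Gamma$ finite. A map of degree $0$ is then a $\Gamma$-cover together with an equivariant map to $U$, which is constant on each connected component of the cover. If $H$ is the stabilizer of one component, this amounts to a connected $H$-cover and a point of $U^H$. Hence
$$\fX^H\times\eK^\circ_{g,n}(BH)\to\eK_{g,n}(\fX,0)$$
is proper and \'etale onto the locus of maps with monodromy group isomorphic to $H$. Its fibers are $[\Aut(H)/H]$, so it has degree $|\Aut(H)|/|H|$.

In particular $\eK_{g,n}(\fX,0)$ is smooth, and its virtual class pulls back to the Euler class of $\bigoplus_\sigma T_\sigma\boxtimes R^1\pi_*f^*\sigma$. Where the $i$th marking has monodromy $h_i$, the map $e_i$ pulls back to $\varepsilon_{h_i}$. Expanding the Euler class leaves integrals over $\fX^H$ multiplied by twisted classes of $BH$, restricted to connected covers. The restriction is removed by induction on $|H|$, since a disconnected cover is induced from a connected cover for a proper subgroup. Finally, Proposition \ref{prop:twisted} reduces twisted classes of $BH$ to untwisted ones. These are explicit multiples of monomials in the $\psi_i$ \cite{JK}.
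\end{proof}

\section{The recursion}
\label{sec:recursion}

\subsection{Preliminaries}

Let $\bT=\bC^*$ act on a projective stack $\fM$, and let $u$ be the equivariant parameter. The fixed locus is the zero locus of the generating vector field, and its components are projective stacks. A finite cover of $\bT$ acts trivially on them, so we allow rational weights. The \emph{ends} of a nonconstant orbit are its limits at $0$ and $\infty$.

\begin{definition}
\label{def:simple}
The action is \emph{simple with source} $\fF$ if
\begin{enumerate}
\item every nonconstant orbit has an end on a fixed component of codimension $1$, and
\item $\fF$ is a fixed component whose normal bundle $N$ is nonzero and has a single weight $w>0$.
\end{enumerate}
\end{definition}

We fix such an action until the end of section \ref{subsec:loc}.

\begin{lemma}
\label{lem:lift}
Every $\gamma\in H^*(\widehat{\fF})$ has a classically computable extension $\tilde\gamma\in H^*_{\bT}(\widehat{\fM})$ whose restriction to $H^*(\widehat{\fF})[u]$ equals $\gamma$. In particular, $H_2(\fF)\to H_2(\fM)$ is injective.
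\end{lemma}

\begin{proof}
We may assume that $\gamma$ is supported on one component $F$ of $\widehat{\fF}$. Let $M$ be the component of $\widehat{\fM}$ containing $F$. It is projective with quotient singularities, so it satisfies Poincar\'e duality. All normal weights along $F$ are positive. Hence the points of $M$ whose limit at $0$ lies in $F$ form a dense open set $U$, with an invariant retraction $q:U\to F$. It follows that $M$ contains no other component of $\widehat{\fF}$.

Let $\Gamma\subseteq M\times F$ be the closure of the graph of $q$. Define $\tilde\gamma=\mathrm{pr}_{1*}(\mathrm{pr}_2^*\gamma\cap[\Gamma])$ on $M$, and $\tilde\gamma=0$ elsewhere. Its restriction to $U$ is $q^*\gamma$.
\end{proof}

\subsection{Chains of orbits}

Consider a $\bT$-fixed twisted stable map to $\fM$. A component of the curve which does not map into the fixed locus is a $\bP^1$, with special points at most at $0$ and $\infty$, covering the closure of an orbit. We call it a \emph{link}. A node joining two links is \emph{neutral} if the two tangent weights there add up to $0$. A \emph{chain} is a sequence of links joined at neutral nodes.

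A neutral node maps to a fixed component with normal weights of both signs, which cannot be a divisor. So condition (1) implies that a chain has at most two links. If it has two, then both of its ends lie on fixed divisors.

In a family of fixed maps, a node can be smoothed only if its smoothing parameter has weight $0$. Therefore chains, marked at their two ends, form an open and closed part of the fixed locus of $\eK_{0,2}(\fM,\beta')$. We call its connected components \emph{edge stacks}. Infinitesimal automorphisms and deformations of the pointed curve underlying a chain have weight $0$. So the virtual normal bundle $N_{\fE}$ of an edge stack $\fE$ is the moving part of $R\pi_*f^*T\fM$.

\begin{prop}
\label{prop:edge}
Each edge stack $\fE$ is smooth and its virtual class is $[\fE]$. The integrals
\begin{equation}
\label{eq:edge}
\int_{\fE}\frac{\psi_1^i\,\psi_2^j\,e_1^*\gamma\,e_2^*\gamma'}{\Eu(N_{\fE})}
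\end{equation}
are classically computable.
\end{prop}

\begin{proof}
Let $C$ be a link and let $x$ be an end mapping to a fixed divisor. Every weight of $f^*T\fM$ at $x$ is zero or has the sign of the weight of $T_xC$. Hence every invariant section of $f^*T\fM$ over the open orbit of $C$ extends across $x$. The \v{C}ech complex of the two standard charts then shows that $H^1(C,f^*T\fM)^{\bT}=0$. The same holds after twisting by the ideal sheaf of the other end. For a chain $C_1\cup C_2$ with node $y$, the sequence
$$0\to f^*T\fM|_{C_1}(-y)\to f^*T\fM\to f^*T\fM|_{C_2}\to0$$
gives the same vanishing. Thus the fixed obstructions vanish, even relative to deformations of the curve. This proves the first assertion. It also shows that the universal curve over $\fE$ is smooth, and that the reducible chains form a smooth divisor $\Delta$. Up to the usual finite gluing map, each component of $\Delta$ is a component of a transverse fiber product of two edge stacks of irreducible chains.

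Suppose the $i$th end lies on a fixed divisor with normal bundle $N'$, and let $d\in\bQ_{>0}$ be the contact order, measured on the coarse curve. The leading coefficient of $f$ gives $d\,\psi_i=-e_i^*c_1^{\bT}(N')$. If $\Delta$ is empty, then $\psi_1+\psi_2=0$, and otherwise both ends lie on divisors. In either case both cotangent classes are pulled back by evaluation maps.

Next apply the equivariant Riemann-Roch theorem to the universal curve over $\fE$. All terms are supported at the markings or the nodes, except for one integral along the fibers. The fixed locus in the universal curve consists of the markings and the nodes, so the Atiyah-Bott formula moves this term there too. Hence $\ch^{\bT}(N_{\fE})$, and with it $\Eu(N_{\fE})^{-1}$, is an explicit expression in the cotangent classes and the Chern classes of the eigenbundles of $T\fM$ at the ends, plus the pushforward from $\Delta$ of such an expression involving the node as well. Here we use that $c_1(N_{\Delta/\fE})$ is a rational multiple of the sum of the cotangent classes at the node. After splitting the diagonal at the node, (\ref{eq:edge}) is reduced to pairings with the cycles $(e_1,e_2)_*[\fE']$, where $\fE'$ is $\fE$ or one of the edge stacks occurring in $\Delta$.

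It remains to describe these cycles. On its open orbit, a link is a map from $\bC^*$ to a single point $o$ of the stack of nonconstant orbits, together with a monomial section of the induced $\bT$-torsor. It is therefore determined by $o$, a monodromy element $h\in\Aut(o)$, and a rational exponent, and such data extend uniquely to a link. So the irreducible chains in $\fE'$ are parametrized by a component of the inertia stack of the stack of orbits joining two given fixed components. The cycle $(e_1,e_2)_*[\fE']$ is the closure of the cycle traced out by their ends, divided by the order of the automorphism group of a general link. This is classical.
\end{proof}

\subsection{Localization}
\label{subsec:loc}

We apply virtual localization \cite{GP,CKL} to $\eK_{g,n}(\fM,\beta)$. The bookkeeping for twisted curves is as in \cite{Li}, and chains are treated as in \cite{MM}.

A fixed map has a decorated graph $\Gamma$. Its edges $\epsilon$ are the maximal chains. Its vertices $v$ are the connected components of the preimage of the fixed locus, other than the neutral nodes. A vertex is either a single point or a twisted stable map to a fixed component $\fF_v$, whose normal bundle we denote $N_v$. The graph is locally constant on the fixed locus. Gluing maps a fiber product of edge stacks and stacks $\eK_{g_v,n_v}(\fF_v,\beta_v)$, taken over rigidified inertia stacks, onto the locus with graph $\Gamma$. The degree of this map is determined by $\Aut(\Gamma)$ and the orders of twisting at the nodes \cite[\S 5]{AGV}.

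Normalize the curve at the nodes $x$ which are ends of edges. The fixed part of the resulting exact sequence shows that the virtual class is the diagonal pullback of the product of the vertex classes and the classes $[\fE_\epsilon]$. The moving part shows that the inverse Euler class of the virtual normal bundle is
\begin{equation}
\label{eq:euler}
\prod_v\frac1{\Eu(R\pi_*f^*N_v)}\;\prod_\epsilon\frac1{\Eu(N_{\fE_\epsilon})}\;\prod_x\frac{r_x\,\Eu(N_x)}{-\psi_x'-\psi_x''}\;\prod_y(-\psi_y).
\end{equation}
Here $v$ runs over the vertices which are curves, and $y$ runs over the ends of edges which are neither nodes nor markings. The integer $r_x$ is the order of twisting at $x$, and $N_x$ is the part of the normal bundle of the fixed locus on which the stabilizer of $x$ acts trivially. The classes $\psi_x'$ and $\psi_x''$ are the equivariant cotangent classes of the two branches. Their sum has nonzero weight.

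The map $\rho$ contracts the edges, so it factors through the moduli spaces of curves attached to the vertices. Expand (\ref{eq:euler}) in powers of $u$ and split the diagonals. What remains are edge integrals (\ref{eq:edge}) and twisted classes of the $\fF_v$. Propositions \ref{prop:twisted} and \ref{prop:edge} now give the following.

\begin{lemma}
\label{lem:cont}
The contribution $\mathrm{Cont}(\Gamma)$ of a graph to an equivariant Gromov-Witten class of $\fM$ of genus $g$ is a Laurent polynomial in $u$. Each coefficient is a classically computable linear combination of classes (\ref{eq:compound}). The $\theta_j$ are Gromov-Witten classes of the stacks $\fF_v$ of genus at most $g$, and the curve classes of those coming from $v$ add up to $\beta_v$.
\end{lemma}

\begin{prop}
\label{prop:recursion}
Let $\beta\in H_2(\fF)$, and suppose that each $\gamma_i$ is supported on one component of $\widehat{\fF}$, on which $N$ has age $\age_i(N)$. Assume that
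$$r:=c_1(N)\cdot\beta+\rk(N)(1-g)-\sum_{i=1}^n\age_i(N)$$
is a positive integer. Then
\begin{equation}
\label{eq:recursion}
\Omega^{\fF}_{g,\beta}(\gamma_1\psi^{k_1},\ldots,\gamma_n\psi^{k_n})=-w^r\sum_{\Gamma\ne\Gamma_0}\mathrm{Coeff}_{u^{-r}}\,\mathrm{Cont}(\Gamma).
\end{equation}
The contributions are those to $\Omega^{\fM}_{g,\beta}(\tilde\gamma_1\psi^{k_1},\ldots,\tilde\gamma_n\psi^{k_n})$, and $\Gamma_0$ is the graph with no edges and one vertex, lying in $\fF$.
\end{prop}

\begin{proof}
Since $\eK_{g,n}(\fM,\beta)$ is proper, the equivariant class lies in $H_*(\Mbar_{g,n})[u]$. Its coefficient of $u^{-r}$ is therefore $0$. By Lemma \ref{lem:lift}, the locus with graph $\Gamma_0$ is $\eK_{g,n}(\fF,\beta)$, and the integrand restricts there to $\prod\psi_i^{k_i}e_i^*\gamma_i$, which does not involve $u$. On its support, $R\pi_*f^*N$ has rank $r$ by the Riemann-Roch theorem for twisted curves \cite[\S 7.2]{AGV}. Hence
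$$\Eu(R\pi_*f^*N)^{-1}=(wu)^{-r}\big(1+O(u^{-1})\big).$$
So the coefficient of $u^{-r}$ in $\mathrm{Cont}(\Gamma_0)$ is $w^{-r}$ times the left side of (\ref{eq:recursion}).
\end{proof}

If $r$ is not an integer, then the relevant part of the moduli stack is empty and the class is $0$.

\subsection{First applications}

It is essential in the next statement that $\fM$ may depend on the class being computed.

\begin{cor}
\label{cor:criterion}
Let $\fF$ be a projective stack and let $A$ be an ample line bundle on its coarse space. Suppose that for all $g$, $n$, and effective $\beta\ne0$, there is a projective stack $\fM$ with a simple action with source $\fF$ such that
\begin{enumerate}
\item $c_1(N)\cdot\beta>\rk(N)(g+n)$,
\item some ample class on $\fM$ restricts to a multiple of $A$, and
\item the other fixed components of $\fM$ reduce to $\sS$.
\end{enumerate}
Then $\fF$ reduces to $\sS$.
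\end{cor}

\begin{proof}
We use induction on the integer $A\cdot\beta$, for all $g$ and $n$ at once. Proposition \ref{prop:zero} covers $\beta=0$. Otherwise (1) gives $r>0$, since each age is less than $\rk(N)$. So (\ref{eq:recursion}) applies. If $\Gamma\ne\Gamma_0$ has a vertex $v$ in $\fF$, then it also has an edge. This edge has positive degree for the ample class in (2), so $A\cdot\beta_v<A\cdot\beta$. By Lemma \ref{lem:cont}, the right side of (\ref{eq:recursion}) involves only classes of $\fF$ of smaller degree and classes of the other fixed components.
\end{proof}

\begin{prop}
\label{prop:bundle}
Let $E$ be a nonzero vector bundle on a projective stack $\fX$. Then $\fX$ reduces to the bundle of lines $\bP(E)$.
\end{prop}

\begin{proof}
Let $\fM=\bP(\sO\oplus(E\otimes A^m))$, with $\bT$ scaling the second summand. The fixed components are the zero section, with normal bundle $E\otimes A^m$, and the divisor $\bP(E)$ at infinity. Every nonconstant orbit has an end on this divisor. Condition (1) holds for large $m$. For (2), add a large multiple of $A$ to the divisor at infinity, which is relatively ample and disjoint from the zero section.
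\end{proof}

\begin{prop}
\label{prop:gerbe}
Let $\fG$ be the gerbe of $k$th roots of a line bundle $E$ on a projective stack $\fY$. Then $\fG$ reduces to $\fY$.
\end{prop}

\begin{proof}
Replacing $E$ by $E\otimes A^{km}$ does not change $\fG$. Let $\fM$ be the $k$th root stack of $\bP(\sO\oplus(E\otimes A^{km}))$ along the zero section, with the action which scales the fibers. The fixed components are two divisors, namely $\fG$ and the section $\fY$ at infinity. The normal bundle of $\fG$ has first Chern class $c_1(E)/k+m\,c_1(A)$. Conditions (1) and (2) follow as before.
\end{proof}

\section{Variation of the quotient}
\label{sec:git}

\subsection{Preliminaries}

Let $G$ be any connected reductive group, with maximal torus and Borel subgroup $T\subseteq B$. A \emph{flagged} $G$-variety is a smooth connected projective $G$-variety $Z$ with an equivariant morphism to $G/B$. Let $Z_B$ be the fiber over the base point. It is $B$-stable and meets every $G$-orbit. A character $\chi$ of $T$ gives a linearized line bundle $\sO(\chi)$, pulled back from $G/B$, such that $T$ acts on $\sO(\chi)|_{Z_B}$ through $\chi$. The characters which are ample on $G/B$ are the lattice points of a nonempty open cone.

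This section proves the following.

\begin{thm}
\label{thm:flagged}
Let $Z$ be a flagged $G$-variety and let $L$ be an ample linearized line bundle for which $Z^{ss}=Z^s\ne\emptyset$. Then $[Z^{ss}/G]$ reduces to the components of $Z^T$.
\end{thm}

The proof is by induction on $\dim T$. If $T$ is trivial, then so is $G$, and there is nothing to prove. We assume from now on that $T$ is nontrivial.

\begin{lemma}
\label{lem:ray}
There is a character $\chi$ such that the rational linearizations $L_t=L\otimes\sO(t\chi)$ for $t\in\bQ_{\ge0}$ are ample and have the following properties.
\begin{enumerate}
\item For large $t$, no point is $L_t$-semistable.
\item Suppose $z$ is $L_t$-semistable and a maximal torus $S$ of its stabilizer $G_z$ is nontrivial. Then $\dim S=1$, the weight of $S$ on $L_s|_z$ is a nonconstant affine function of $s$ vanishing at $t$, and $t$ belongs to a finite set of positive numbers.
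\end{enumerate}
\end{lemma}

\begin{proof}
As $z$ varies in $Z_B$, there are finitely many pairs $(S,\omega)$, where $S=(T_z)^\circ$ is nontrivial and $\omega$ is its character on $L|_z$. Choose $\chi\ne0$, ample on $G/B$, so that $\chi|_S\ne0$ for every pair, and so that $\chi|_S$ is not a rational multiple of $\omega$ when $\dim S\ge2$. These conditions exclude finitely many proper subspaces.

For (1), choose a one-parameter subgroup $\lambda$ of $T$ with $\langle\chi,\lambda\rangle>0$. For large $t$, the weights of $\lambda$ on $L_t$ at its fixed points in $Z_B$ are all positive. By the Hilbert-Mumford criterion, every point of $Z_B$, and hence of $Z$, is then unstable.

In (2) we have $t>0$, because $L$-semistable points have finite stabilizers. After translating $z$, we may assume that $z\in Z_B$, so that $G_z\subseteq B$. After a further translation by $B$, we have $S=(T_z)^\circ$. Semistability forces $\omega+t\chi|_S=0$, and the assertions follow from the choice of $\chi$.
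\end{proof}

We call the values of $t$ in (2) \emph{critical}. We will use the following fact twice: if no semistable point is fixed by a nontrivial torus, then all semistable points are stable. Indeed, closed orbits in the semistable locus have reductive stabilizers, which must then be finite, and an orbit of dimension $\dim G$ cannot lie in the boundary of another. In particular, for noncritical $t$ the quotient
$$\fX_t=[Z^{ss}(L_t)/G]$$
is a projective stack or is empty.

\subsection{The master space}

Let $t_+<t_-$ be noncritical values with at most one critical value $c$ between them, and assume that $\fX_{t_+}$ is nonempty. Let $L_\pm$ be line bundles which are positive multiples of $L_{t_\pm}$. For an integer $a>0$, let
$$P=\Proj_Z\,\Sym(L_+^a\oplus L_-),$$
linearized by the ample line bundle $\sO(1)$. It has two sections $Z_+$ and $Z_-$, on which $\sO(1)$ restricts to $L_+^a$ and $L_-$. The normal bundle of $Z_+$ is
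\begin{equation}
\label{eq:normal}
N=L_+^a\otimes L_-^{-1}.
\end{equation}
The complement $P^\circ$ of the two sections is the $\bC^*$-torsor of $N$. Let $\bT$ act on $P$ by scaling $N$, and set $\fM_a=[P^{ss}/G]$. Increasing $a$ makes $N$ more positive without changing which walls are crossed.

\begin{prop}
\label{prop:master}
The stack $\fM_a$ is projective, and the action is simple with source $\fX_{t_+}$. Every other fixed component is either $\fX_{t_-}$ or a gerbe of roots of a line bundle on a stack $[Y^{ss}/G']$. Here $G'$ is connected reductive of rank $\dim T-1$, and $Y$ is a flagged $G'$-variety with $Y^{ss}=Y^s$. The fixed components of a maximal torus of $G'$ in $Y$ are isomorphic to components of $Z^T$.
\end{prop}

\begin{proof}
The invariant sections of $\sO(m)$ are
\begin{equation}
\label{eq:sections}
\bigoplus_{i+j=m}H^0(Z,L_+^{ai}\otimes L_-^j)^G.
\end{equation}
So a point of $Z_\pm$ is semistable if and only if it is $L_\pm$-semistable, and then its stabilizer is finite. A point $p\in P^\circ$ over $z$ is semistable if and only if $z$ is $L_t$-semistable for some $t\in[t_+,t_-]$. Suppose this holds and $S\subseteq G_z$ is a nontrivial torus. By Lemma \ref{lem:ray}, we have $t=c$ and $\dim S=1$, and the weights of $S$ on $L_+|_z$ and $L_-|_z$ have opposite signs. Thus $S$ has nonzero weight on $N|_z$ and does not fix $p$. It follows that $P^{ss}=P^s$, so $\fM_a$ is a projective stack. The two sections give fixed divisors $\fX_{t_+}$ and $\fX_{t_-}$, the second possibly empty.

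Now let $p\in P^\circ$ be a semistable point over $z$ whose image in $\fM_a$ is fixed. Then $G_z$ acts transitively on the fiber $P^\circ_z\cong\bC^*$, with finite kernel. So $S=(G_z)^\circ$ is a one-dimensional torus. Let $C$ be its centralizer, which is connected and reductive, and let $Y$ be the component of $Z^S$ containing $z$. The group $G'=C/S$ has rank $\dim T-1$, and it acts on $Y$ and on a multiple of $L_c|_Y$. Each component of $(G/B)^S$ is a flag variety of $C$, hence of $G'$, so $Y$ is flagged. A maximal torus of $C$ is maximal in $G$, which gives the last assertion of the proposition.

A point of $Y$ is $L_c$-semistable for $G$ if and only if it is so for $G'$. Indeed, the optimal parabolic subgroup of a $G$-unstable point contains its stabilizer, and each of its maximal tori contains a destabilizing one-parameter subgroup \cite{Ke}. So there is one commuting with $S$. Consequently all points of $P^\circ$ over $Y^{ss}$ are semistable and have fixed image in $\fM_a$. By the previous paragraph, $(G_y)^\circ=S$ for every $y\in Y^{ss}$. Hence $Y^{ss}=Y^s$ for $G'$.

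Consider the stack $\fG=[P^\circ|_{Y^{ss}}/C]$ over $\fY=[Y^{ss}/G']$. Characters of a subtorus extend to a maximal torus, so some bundle $E_1=\sO(\chi_1)|_Y$ has $S$-weight $\pm1$. It identifies $[Y^{ss}/C]$ with $\fY\times B\bC^*$. Choosing the sign suitably, we can write $N|_Y=E\otimes E_1^{-k}$, where $k>0$ and $E$ has $S$-weight $0$. Thus $E$ descends to $\fY$. A trivialization of $N$ is an isomorphism $E_1^k\cong E$, so $\fG$ is the gerbe of $k$th roots of $E$.

If $g\in G$ carries a point of $Y^{ss}$ into $Y^{ss}$, then it normalizes $S$. It also preserves the nonzero weight of $S$ on $L_+|_Y$, so it lies in $C$. Hence the proper map from $\fG$ to the fixed locus of $\fM_a$ is injective on points and bijective on stabilizers. There are finitely many pairs $(S,Y)$ up to conjugacy. Their images are disjoint and cover the fixed locus outside $\fX_{t_\pm}$. Since $\fG$ and the fixed locus are smooth, $\fG$ maps isomorphically onto a fixed component.

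It remains to check condition (1) of Definition \ref{def:simple}. A section in the summand $(i,j)$ of (\ref{eq:sections}) can be nonzero on $Y$ only if $L_+^{ai}\otimes L_-^j$ has $S$-weight $0$. This determines $j/m$ in terms of $c$, independently of $(S,Y)$. So $\bT$ has the same weight on the ample class $\sO(1)$ along all the gerbes $\fG$. The weights at the two ends of a nonconstant orbit differ, so one end lies on $\fX_{t_+}$ or $\fX_{t_-}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flagged}]
Choose noncritical values $0=t_0<t_1<\cdots<t_l$, with at most one critical value between neighbors, so that $\fX_{t_l}$ is empty. We show by descending induction on $i$ that each nonempty $\fX_{t_i}$ reduces to the components of $Z^T$.

Apply Corollary \ref{cor:criterion} to the stacks $\fM_a$ for $t_+=t_i$ and $t_-=t_{i+1}$, taking for $A$ a power of $L_+$ which descends to the coarse space of $\fX_{t_i}$. By (\ref{eq:normal}),
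$$c_1(N)\cdot\beta=a\,L_+\cdot\beta-L_-\cdot\beta,$$
so (1) holds for large $a$. The class $\sO(1)$ gives (2). Condition (3) holds for $\fX_{t_{i+1}}$ by the descending induction. It holds for the gerbes by Proposition \ref{prop:gerbe} and the induction on $\dim T$.
\end{proof}

\section{Reconstruction}
\label{sec:reconstruction}

\subsection{The main theorems}

We need the following result on stability \cite[Theorem 2.1]{Re}. Let $\varphi:W'\to W$ be an equivariant morphism of projective varieties, let $L$ be an ample linearization on $W$, and let $L'$ be a relatively ample one on $W'$. Then for the linearization $\varphi^*L^m\otimes L'$ with $m$ large,
\begin{equation}
\label{eq:relative}
\varphi^{-1}(W^s)\subseteq(W')^s\subseteq(W')^{ss}\subseteq\varphi^{-1}(W^{ss}).
\end{equation}

\begin{thm}
\label{thm:git}
Let $G$ be a connected reductive group whose derived subgroup is a product of special linear groups, and let $T$ be a maximal torus. Let $W$ be a smooth connected projective $G$-variety with an ample linearization for which $W^{ss}=W^s\ne\emptyset$. Then $[W^{ss}/G]$ reduces to the components of $W^T$.
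\end{thm}

\begin{proof}
The standard representations of the special linear factors extend to $G$, because their highest weights extend to $T$. So $G/B$ is a product of varieties of complete flags in representations of $G$. Therefore $[(W^{ss}\times G/B)/G]$ is an iterated projective bundle over $[W^{ss}/G]$. By Proposition \ref{prop:bundle}, the base reduces to this bundle. By (\ref{eq:relative}), the bundle is a quotient of the flagged variety $Z=W\times G/B$ to which Theorem \ref{thm:flagged} applies. Since $(G/B)^T$ is finite, the components of $Z^T$ are copies of those of $W^T$.
\end{proof}

The next statement is presumably well known.

\begin{prop}
\label{prop:presentation}
Every projective stack is isomorphic to $[W^{ss}/GL_N]$ for a smooth connected projective variety $W$ with $W^{ss}=W^s$.
\end{prop}

\begin{proof}
A smooth separated Deligne-Mumford stack with quasi-projective coarse space in characteristic $0$ is a quotient stack \cite[Theorem 4.4]{Kr}. So $\fX=[V/G]$ with $G=GL_N$, where $V$ is smooth, connected, and affine over the coarse space $X$. The direct image of $\sO_V$ on $X$ is generated as an algebra by a $G$-stable coherent subsheaf. This subsheaf is a quotient of $R\otimes\sO_X(-k)$ for some representation $R$. Hence $V$ is a closed subvariety of the complement of the hyperplane at infinity $\partial$ in a projective bundle over $X$. Let $\overline V$ be its closure, linearized by $\sO(\partial)\otimes\sO_X(m)$ with $m$ large.

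The products of the equation of $\partial$ with sections of $\sO_X(m)$ are invariant. Their nonvanishing loci are affine and cover exactly $V$. Stabilizers on $V$ are finite, so $V$ consists of stable points and is the preimage of an open subset of $\overline V/\!\!/G$. That subset is $X$, which is proper, so it is all of $\overline V/\!\!/G$. Thus $\overline V^{ss}=\overline V^s=V$. Now let $W\to\overline V$ be an equivariant projective resolution which is an isomorphism over $V$, and apply (\ref{eq:relative}).
\end{proof}

Combining the last two results proves the reconstruction theorem.

\begin{thm}
\label{thm:main}
Every smooth, connected, proper Deligne-Mumford stack over $\bC$ with projective coarse moduli space reduces to a finite collection of smooth projective varieties. The collection is independent of the genus, the curve class, and the insertions.
\end{thm}

\subsection{The algorithm}

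Fix a presentation as in Theorem \ref{thm:git}. For each flagged variety which occurs, fix also $\chi$ and the values $t_i$. The proofs then give the following procedure.

\begin{algorithm}
Let $\fF$ be one of the stacks occurring above. Compute a class $\Omega^{\fF}_{g,\beta}$ as follows.
\begin{enumerate}
\item If $\beta=0$, use Proposition \ref{prop:zero}.
\item If $\fF$ is the quotient of a flagged variety by the trivial group, then it is a component of $W^T$, and the class is part of the input.
\item In all other cases, choose $\fM$ with source $\fF$. Use Proposition \ref{prop:bundle} if $\fF$ is a stage of the flag tower below the top, Proposition \ref{prop:gerbe} if it is a root gerbe, and Proposition \ref{prop:master} if it is some $\fX_{t_i}$. Take $m$ or $a$ so large that $c_1(N)\cdot\beta>\rk(N)(g+n)$.
\item Apply (\ref{eq:recursion}), expand the right side by Lemma \ref{lem:cont}, and repeat for each class which appears.
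\end{enumerate}
\end{algorithm}

\begin{proof}[Justification]
Each step calls for finitely many classes. Each of them has smaller degree on the same stack, or lives on a later stack. A later stack is obtained by moving up the flag tower, increasing the index $i$, passing to a gerbe over a quotient by a group of smaller rank, or removing that gerbe. No sequence of such moves is infinite.
\end{proof}

\subsection{Applications}

Let $\fX=[W^{ss}/G]$ be as in Theorem \ref{thm:git}.

\begin{cor}
Suppose that the cohomology of each component of $W^T$ is generated by divisors. Then all genus $0$ invariants of $\fX$, with arbitrary twisted insertions, are determined by classical computations from the genus $0$ primary $2$-point invariants of these components.
\end{cor}

\begin{proof}
Only genus $0$ invariants of the components occur in the reduction. Descendants are removed by the divisor equation and the topological recursion relations, and then the first reconstruction theorem \cite{KM} applies.
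\end{proof}

\begin{cor}
\label{cor:taut}
If the Gromov-Witten classes of the components of $W^T$ are tautological in genus at most $g$, then so are those of $\fX$. In particular, the Levine-Pandharipande conjecture for smooth projective varieties implies the same statement for all projective stacks.
\end{cor}

\begin{proof}
Tautological classes are preserved by pushforward along gluing and forgetful maps. For the last assertion, use Proposition \ref{prop:presentation}. It does not matter whether the conjecture is stated with descendants, since $\psi_i$ differs from the pullback of the cotangent class on $\Mbar_{g,n}$ by boundary terms.
\end{proof}

\begin{cor}
The Gromov-Witten classes of the following stacks are tautological in every genus, and the algorithm computes them.
\begin{enumerate}
\item Quotients $[W^{ss}/G]$ as in Theorem \ref{thm:git}, where $W$ is a product of Grassmannians of subspaces in representations of $G$.
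\item Moduli spaces of stable representations of an acyclic quiver, for an indivisible dimension vector and a generic stability condition.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), the components of $W^T$ are products of Grassmannians of weight spaces. Their Gromov-Witten classes are explicit tautological classes by \cite{GP,FP}.

In (2), let $R$ be the space of representations, and let $G$ be the product of general linear groups modulo scalars. Since the dimension vector is indivisible, the derived subgroup of $G$ is the product of the special linear groups. Since the quiver is acyclic, $R$ has no nonconstant invariants. So the $\sO(1)$-semistable locus of $W=\bP(\bC\oplus R)$ is $R$. Twisting a large power of $\sO(1)$ by the stability character exhibits the moduli space as a quotient of type (1).
\end{proof}

Finally, the invariants of curves are known \cite{OP} and their classes are tautological \cite{Ja}. Using the variety $W$ from the introduction, the algorithm therefore computes the invariants of $\bP^2_{D,r}$ for every $r$ and every genus, and Corollary \ref{cor:taut} shows that its classes are tautological.

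\end{document}
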